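\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pd}{\partial}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{corollary}[theorem]{Corollary}

\title[Distance comparison for mean curvature flow]{Distance comparison for mean curvature flow holds for surfaces and fails in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ratio of intrinsic to extrinsic distance on a closed connected embedded surface in $\R^3$ remains bounded under mean curvature flow up to the first singular time. This extends Huisken's chord-arc bound from curves to surfaces, and strengthens the recent resolution of the bounded diameter conjecture to an estimate at all scales. The same bound holds for two-convex hypersurfaces of any dimension. In every dimension $n\ge3$, however, we construct a three-convex flow for which the ratio tends to infinity.
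\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow moves a hypersurface in the direction in which its area decreases fastest. Let $\{M_t\}_{t\in[0,T)}$ be a maximal smooth mean curvature flow of closed connected embedded hypersurfaces in $\R^{n+1}$, and let $d_t$ be the intrinsic distance on $M_t$. The flow preserves embeddedness, so the \emph{chord-arc constant}
\[
\Lambda(t):=\sup\left\{\frac{d_t(x,y)}{|x-y|}:x,y\in M_t,\ x\ne y\right\}
\]
is bounded on compact subsets of $[0,T)$. For planar curves, the distance comparison principle of Huisken \cite{Hu98} shows that it is bounded on all of $[0,T)$. Andrews--Bryan \cite{AB} found a sharp form of this principle, and Bryan--Langford--Zhu \cite{BLZ} established the sharp form on the round sphere (see also \cite{Ed,LZ} for other ambient spaces and for free boundaries). These arguments rely on the arclength parametrisation and apply only to curves. We determine the dimensions in which the bound itself is true.

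\begin{theorem}\label{thm:main}
If $n=2$, or if $n\ge3$ and $M_0$ is two-convex, then there is a constant $C<\infty$ such that
\begin{equation}\label{eq:main}
d_t(x,y)\le C|x-y|\quad\text{for all } x,y\in M_t \text{ and all } t\in[0,T).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:counter}
For every $n\ge3$ there is a three-convex embedded hypersurface $M_0\subset\R^{n+1}$, diffeomorphic to $S^1\times S^{n-1}$, for which $\Lambda(t)\to\infty$ as $t\to T$.
\end{theorem}

Here \emph{$m$-convex} means that the sum of the smallest $m$ principal curvatures is positive. Thus the chord-arc bound holds for all embedded initial data exactly when $n\le2$, and two-convexity cannot be relaxed to three-convexity. For surfaces, nothing is assumed about the curvature, the genus or the singularities. The constant in \eqref{eq:main} depends on $M_0$; it is obtained by compactness and is not explicit.

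Two consequences of the estimate for curves were already known in higher dimensions. The first is the absence of collapsing. Andrews \cite{An} gave a two-point proof of noncollapsing for mean convex flows, and Bamler--Kleiner \cite{BK} proved that all blow-up limits of embedded surfaces have multiplicity one. These properties alone do not imply \eqref{eq:main}, since the flows of Theorem \ref{thm:counter} are mean convex and so have both. The second is a bound for the intrinsic diameter. This was proved for two-convex flows by Gianniotis--Haslhofer \cite{GH}, under assumptions on the singularities by Du \cite{Du}, and for all embedded surfaces by Huang--Jiang \cite{HJ}, who thereby settled Haslhofer's bounded diameter conjecture. These are the results closest to Theorem \ref{thm:main}. A diameter bound is equivalent to \eqref{eq:main} for pairs with $|x-y|$ bounded below, whereas \eqref{eq:main} also requires that arbitrarily close points be joined by correspondingly short paths. Our proof does not use the diameter bounds, and so recovers them.

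As for curves, we study a pair of points at which the ratio is nearly largest. We rescale so that their chord has unit length, and use the description of blow-up limits recalled in Section \ref{sec:prelim}, which rests on \cite{BK,CHH,CM15}. In Section \ref{sec:chordarc} we show that the two points are joined within a ball of bounded radius, and that regular regions and necks contribute a bounded amount to their distance. (The use of the \L ojasiewicz inequality to keep necks straight is due to Colding--Minicozzi \cite{CM15,CM25} and Gianniotis--Haslhofer \cite{GH}.) The key observation is that the remaining singularities need no analysis. They are countable, so they can be covered by balls of small total radius, and the cost of crossing these balls is a small fraction of the very ratio being estimated. Consequences are recorded in Section \ref{sec:final}. When $n\ge3$, a collapsing cylinder can have a two-dimensional axis, which leaves room for a narrow slit to cut into it. In Section \ref{sec:counter} we arrange that the tip of such a slit arrives exactly at the first singularity. We use a continuity argument in the spirit of the degenerate neckpinch of Altschuler--Angenent--Giga \cite{AAG}, together with the normal form of Sun--Xue \cite{SX}.

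\section{Preliminaries}\label{sec:prelim}

We write $M_t=F(M,t)$, where $\pd_tF=\vec H=\Delta F$. The \emph{Gaussian integral} of a hypersurface $\Sigma$ with centre $p$ and scale $r$ is
\[
\cF_{p,r}(\Sigma):=(4\pi r^2)^{-n/2}\int_\Sigma \e^{-|x-p|^2/4r^2},
\]
and $\cF:=\cF_{0,1}$. The \emph{entropy} of a flow is the supremum of the Gaussian integrals of its time slices. By Huisken's formula \cite{Hu90}, $\cF_{p,r}(M_{t-r^2})$ is nondecreasing in $r$; its limit as $r\to0$ is the \emph{density} at $(p,t)$. We denote by $\Theta_m$ the entropy of the self-shrinking cylinder $S^m(\sqrt{2m})\times\R^{n-m}$. By \cite{St},
\begin{equation}\label{eq:stone}
\Theta_1>\Theta_2>\dots>\Theta_n>1.
\end{equation}

Until the end of Section \ref{sec:final} we assume the hypotheses of Theorem \ref{thm:main}, and \emph{cylinder} means a round $S^{n-1}\times\R$. A \emph{rescaling sequence} is a sequence of flows
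\[
M^j_t:=r_j^{-1}\big(M_{t_j+r_j^2t}-x_j\big),\qquad -t_j/r_j^2\le t\le0,
\]
where the $x_j$ are bounded, $t_j<T$, $t_j\to T$ and $r_j\to r_\infty\in[0,\infty)$. Each $M^j$ is smooth up to and including time zero, and we denote its intrinsic distance by $d^j_t$. After passing to a subsequence, the $M^j$ converge for $t<0$ to a Brakke flow $\cM$ of finite entropy. If $r_\infty>0$, then $\cM$ is a copy of the original flow with singular time zero. If $r_\infty=0$, then $\cM$ is ancient and is called a \emph{blow-up limit}. By a diagonal argument, the tangent flows of $\cM$ at points $(p,0)$ are self-similarly shrinking blow-up limits. So are its blow-downs when $r_\infty=0$.

Write $\Theta(p)$ for the density of $\cM$ at $(p,0)$, and set $Z:=\{p:\Theta(p)\ge1\}$. Upper semicontinuity of the density and White's regularity theorem \cite{W05} give the following.

\begin{properties}\label{props}\leavevmode
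\begin{enumerate}[(i)]
\item If $p_j\in M^j_{s_j}$ and $(p_j,s_j)\to(p,0)$ along a subsequence, then $p\in Z$.
\item If $\Theta(p)=1$, then, for some $\delta>0$, the flows $M^j$ converge smoothly and with multiplicity one in $B_\delta(p)\times[-\delta^2,0]$.
\end{enumerate}
\end{properties}

We use two known facts about blow-up limits.

\begin{theorem}\label{thm:limits}
Let $\cM$ be a nonempty blow-up limit.
\begin{enumerate}[(a)]
\item If $\cM$ is self-similarly shrinking, then it is $\sqrt{-t}\,\Sigma$ with multiplicity one, where $\Sigma$ is smooth and properly embedded, and $\Sigma\cap B_R$ is connected for all large $R$. Moreover, $\Sigma$ has finitely many ends, which correspond to pairwise disjoint subsets $Y_l$ of the unit sphere. Either $Y_l$ is a closed connected hypersurface of the sphere, and the end is smoothly asymptotic to the cone over $Y_l$; or $Y_l=\{y_l\}$, and the end is smoothly asymptotic to the self-shrinking cylinder with axis $\R y_l$.
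\item If the entropy of $\cM$ is at most $\Theta_{n-1}$, then $\cM$ is, with multiplicity one, a static hyperplane, a shrinking sphere, a shrinking cylinder, a translating bowl or an ancient oval.
\end{enumerate}
\end{theorem}

For $n=2$, part (a) is \cite[Theorems 1.2, 1.7 and 1.10]{BK}, with the connectedness supplied by \cite{CM23}. Part (b) is the classification of Choi--Haslhofer--Hershkovits \cite{CHH}; it applies because $\{M_t\}$, and hence $\cM$, can be continued as a unit-regular cyclic integral Brakke flow. For two-convex flows, blow-up limits are convex, noncollapsed, uniformly two-convex and of multiplicity one \cite{W03,HS,HK}. By \cite{BC,ADS} they all appear in the list in (b), and (a) follows. We shall use only that the flows in this list are smooth and connected until they become extinct, and that spheres and ovals become extinct at a single point.

Call $p\in Z$ \emph{regular} if $\Theta(p)=1$, a \emph{neck point} if some tangent flow of $\cM$ at $(p,0)$ is a shrinking cylinder, and \emph{exceptional} otherwise.

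\begin{lemma}[Cf. \cite{W97}]\label{lem:countable}
The set of exceptional points is countable.
\end{lemma}
\begin{proof}
Let $p$ be exceptional. We claim that, for some $m\in\mathbb N$,
\begin{equation}\label{eq:gap}
\Theta(q)\le\Theta(p)-\tfrac1m\quad\text{whenever}\quad 0<|q-p|<\tfrac1m.
\end{equation}
If not, there are $q_i\to p$, $q_i\neq p$, with $\liminf\Theta(q_i)\ge\Theta(p)$. Rescaling by $|q_i-p|$ gives a tangent flow whose density at $(v,0)$, for some unit vector $v$, is at least its density at the origin. By the equality case of the monotonicity formula, it is invariant under translation by $\R v$. By Theorem \ref{thm:limits} (and \cite{AL} when $n=2$), it is a hyperplane or a cylinder of multiplicity one, a contradiction.

Two distinct points which satisfy \eqref{eq:gap} with the same $m$ are at least $\frac1m$ apart, and the lemma follows.
\end{proof}

We also need the \L ojasiewicz inequality of Colding--Minicozzi \cite[Theorem 6.1]{CM15}. Given $n$ and an entropy bound, there are $K$, $R$, $\varepsilon>0$ and $\beta\in(0,1)$ with the following property. If $\Sigma_\tau$ is a rescaled mean curvature flow, and $\Sigma_\tau\cap B_R$ is a graph of $C^{2,\alpha}$ norm at most $\varepsilon$ over some self-shrinking cylinder for each $\tau\in[m-1,m+1]$, then
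\begin{equation}\label{eq:loj}
|\cF(\Sigma_m)-\Theta_{n-1}|^{1+\beta}\le K\big(\cF(\Sigma_{m-1})-\cF(\Sigma_{m+1})\big).
\end{equation}
We include the derivation of the consequence we need.

\begin{lemma}[Cf. \cite{CM25,GH}]\label{lem:axis}
Let $t_i\to T$ and $0<r_i<\rho_i\to0$. If the rescalings of $\{M_t\}$ about $(x_i,t_i)$ at the scales $\rho_i$ and $r_i$ converge to shrinking cylinders $\sqrt{-t}\,\cC$ and $\sqrt{-t}\,\cC'$, then $\cC=\cC'$.
\end{lemma}
\begin{proof}
Set $\Sigma_\tau:=\e^{\tau/2}(M_{t_i-\e^{-\tau}}-x_i)$ and $I_i:=[-2\log\rho_i,-2\log r_i]$. By monotonicity, $\cF(\Sigma_\tau)\to\Theta_{n-1}$ as $i\to\infty$, uniformly for $\tau$ within any fixed distance of $I_i$. Every limit taken at intermediate scales is therefore self-similar with entropy $\Theta_{n-1}$. It is a cylinder by Theorem \ref{thm:limits}(b), and the convergence is smooth by \cite{W05}. So, for large $i$, \eqref{eq:loj} holds at all integers $m$ within distance one of $I_i$.

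Put $f_m:=\cF(\Sigma_m)-\Theta_{n-1}$, $D_m:=f_{m-1}-f_{m+1}\in[0,1]$ and $\gamma:=\frac{1+\beta}2\in(\frac12,1)$. By \eqref{eq:loj},
\[
|f_{m\pm1}|\le|f_m|+D_m\le CD_m^{1/(2\gamma)}.
\]
The function $\Phi(s):=\operatorname{sign}(s)|s|^{1-\gamma}$ has derivative $(1-\gamma)|s|^{-\gamma}$, so
\[
\Phi(f_{m-1})-\Phi(f_{m+1})\ge c\,D_m^{1/2}.
\]
The sum of the left-hand sides telescopes, and hence $\sum_mD_m^{1/2}\to0$ as $i\to\infty$.

Let $\mu_\tau$ be the Gaussian measure on $\Sigma_\tau$ and let $V:=\vec H+\frac12x^\perp$, so that $D_m=\int_{m-1}^{m+1}\!\int|V|^2d\mu_\tau\,d\tau$. For $\psi\in C^1_c(\R^{n+1})$,
\[
\frac{d}{d\tau}\int\psi\,d\mu_\tau=\int\big(\langle D\psi,V\rangle-\psi|V|^2\big)d\mu_\tau.
\]
By the Cauchy--Schwarz inequality, $\int\psi\,d\mu_\tau$ changes across $I_i$ by at most $C_\psi\sum_mD_m^{1/2}$, which tends to zero. So $\cC$ and $\cC'$ carry the same Gaussian measure.
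\end{proof}

\section{The chord-arc estimate}\label{sec:chordarc}

Throughout this section, $M^j$ is a rescaling sequence with limit $\cM$.

\subsection{Distances in a neck}

Let $p$ be a neck point, and let the unit vector $e$ span the axis of a cylindrical tangent flow at $(p,0)$. Write $\pi(v):=v-\langle v,e\rangle e$. We first control the chords near $p$ which are not nearly parallel to $e$.

\begin{lemma}\label{lem:transverse}
There are $\delta>0$ and $C<\infty$ such that, for all large $j$, all $t\in[-\delta^2,0]$ and all $x,y\in M^j_t\cap B_\delta(p)$,
\[
|\pi(y-x)|\ge\tfrac1{100}|y-x|\quad\Longrightarrow\quad d^j_t(x,y)\le C|x-y|.
\]
\end{lemma}
\begin{proof}
Otherwise there are $j_i\to\infty$, $s_i\to0$ and $x_i,y_i\in M^{j_i}_{s_i}$ tending to $p$ such that, with $r_i:=|x_i-y_i|$,
\[
|\pi(y_i-x_i)|\ge\tfrac1{100}r_i\quad\text{and}\quad r_i^{-1}d^{j_i}_{s_i}(x_i,y_i)\to\infty.
\]
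The translates of $M^{j_i}$ by $-(x_i,s_i)$ converge to the translate of $\cM$ by $-(p,0)$. We may therefore choose $\rho_i\to0$ so slowly that $r_i/\rho_i\to0$ and the rescalings of $M^{j_i}$ about $(x_i,s_i)$ at scale $\rho_i$ converge to the shrinking cylinder with axis $\R e$.

Along a subsequence, the rescalings about $(x_i,s_i)$ at scale $r_i$ converge to a blow-up limit $\cM'$, and $(y_i-x_i)/r_i$ converges to a unit vector $v$ with $\pi(v)\ne0$. The density of $\cM'$ is at least one at $(0,0)$ and at $(v,0)$. Its entropy is at most $\Theta_{n-1}$. Indeed, each Gaussian integral of $\cM'$ is a limit of Gaussian integrals of the $M^{j_i}$. By monotonicity, these are bounded by the integrals with the same spacetime centres at time $s_i-\rho_i^2$, which tend to $\Theta_{n-1}$ because $r_i/\rho_i\to0$.

So $\cM'$ is one of the flows in Theorem \ref{thm:limits}(b), and it does not become extinct before time zero. If it extends smoothly to time zero, then by Properties \ref{props} the rescaled time-zero slices converge locally smoothly, with multiplicity one, to a connected hypersurface. This bounds $r_i^{-1}d^{j_i}_{s_i}(x_i,y_i)$, a contradiction. Hence $\cM'$ becomes extinct at time zero. Since it reaches both $0$ and $v$, it is the shrinking cylinder with axis $\R v$. Lemma \ref{lem:axis} now gives $v=\pm e$, again a contradiction.
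\end{proof}

This is enough to bound the total length of the neck.

\begin{lemma}\label{lem:cover}
There is $C'<\infty$ such that, for all large $j$, the set $U:=M^j_0\cap B_\delta(p)$ is a union of open subsets of $M^j_0$ whose $d^j_0$-diameters sum to at most $C'$.
\end{lemma}
\begin{proof}
Define the width of $U$ at $x\in U$ by
\[
\omega(x):=\sup\big\{|y-x|:y\in U,\ |\pi(y-x)|\ge\tfrac12|y-x|\big\}\le2\delta.
\]
Since $n\ge2$, the tangent space at $x$ contains a direction orthogonal to $e$, so $\omega:=\omega(x)>0$. Choose $x'\in U$ with $\frac12\omega\le|x'-x|\le\omega$ and $|\pi(x'-x)|\ge\frac12|x'-x|$. Lemma \ref{lem:transverse} gives $d^j_0(x,x')\le C\omega$. If $y\in U\cap B_{5\omega}(x)$, then one of $|\pi(y-x)|$ and $|\pi(y-x')|$ is at least $\frac18\omega$, while both $|y-x|$ and $|y-x'|$ are at most $6\omega$. So Lemma \ref{lem:transverse} applies to $(x,y)$ or to $(x',y)$, and
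\begin{equation}\label{eq:width}
d^j_0(x,y)\le7C\omega(x)\quad\text{for all } y\in U\cap B_{5\omega(x)}(x).
\end{equation}

By Vitali's covering lemma, there are $x_i\in U$, with widths $\omega_i$, such that the balls $B_{\omega_i}(x_i)$ are disjoint and the balls $B_{5\omega_i}(x_i)$ cover $U$. For $i\ne l$ we have $|x_l-x_i|\ge\omega_i+\omega_l>\omega_i$. The definition of $\omega_i$ then forces $|\pi(x_l-x_i)|<\frac12|x_l-x_i|$, so
\[
|\langle x_l-x_i,e\rangle|>\tfrac12(\omega_i+\omega_l).
\]
The intervals of length $\omega_i$ centred at $\langle x_i,e\rangle$ are thus disjoint. They lie in an interval of length $4\delta$, so $\sum\omega_i\le4\delta$. By \eqref{eq:width}, the sets $U\cap B_{5\omega_i}(x_i)$ have the required property.
\end{proof}

\subsection{Persistence of connectedness}

The next lemma is where the smoothness of the flow is essential: its conclusion would be false just after a neckpinch.

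\begin{lemma}\label{lem:connected}
If $\cM=\sqrt{-t}\,\Sigma$ is a self-similarly shrinking blow-up limit, then, for all large $j$, any two points of $M^j_0\cap\overline B_1$ are joined by a path in $M^j_0\cap B_3$.
\end{lemma}
\begin{proof}
Let $Y_l$ be as in Theorem \ref{thm:limits}(a). Then $Z\setminus\{0\}$ is the union of the cones over the $Y_l$. Its points are regular for the conical ends. For a cylindrical end, $y_l$ is a neck point with axis $\R y_l$. Fix $\eta\in(0,\frac14)$ so small that the open cones
\[
W_l:=\big\{x\ne0:\operatorname{dist}(x/|x|,Y_l)<\eta\big\}
\]
are disjoint, and set $\rho(t):=\sqrt{1-(2n+1)t}$. Decreasing $\eta$ if necessary, then taking $\sigma>0$ small, and finally taking $j$ large, we may arrange that for all $t\in[-\sigma^2,0]$ we have $\rho(t)<1+\eta$ and:
\begin{enumerate}[(1)]
\item $M^j_t\cap(\overline B_3\setminus B_1)\subset\bigcup_lW_l$;
\item any two points of $M^j_t\cap W_l\cap\pd B_{\rho(t)}$ are joined in $M^j_t\cap B_2$.
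\end{enumerate}
Indeed, (1) follows from Properties \ref{props}(i). For a conical end, Properties \ref{props}(ii) shows that the points in (2) lie in a part of $M^j_t$ which is a small graph over the connected set $\{ry:y\in Y_l,\ \frac12<r<\frac32\}$. For a cylindrical end, two such points $x,y$ lie within $2\eta$ of $y_l$ and satisfy $\langle y-x,y+x\rangle=0$. Hence $|\langle y-x,y_l\rangle|\le2\eta|y-x|$, and Lemma \ref{lem:transverse} gives $d^j_t(x,y)\le4C\eta<\frac12$ if $\eta$ is small.

Call $t\in[-\sigma^2,0]$ \emph{good} if any two points of $M^j_t\cap\overline B_{\rho(t)}$ are joined in $M^j_t\cap B_3$. At a good time they are in fact joined in $M^j_t\cap B_2$. For, by (1), each excursion of a path outside $\overline B_{\rho(t)}$ stays in a single $W_l$, and by (2) we may replace each of the finitely many excursions which leave $B_2$.

For small $\sigma$, the set $\sigma\Sigma\cap B_2$ is connected. Since $M^j_{-\sigma^2}\to\sigma\Sigma$ smoothly, the time $-\sigma^2$ is good for large $j$. Fix such a $j$, and let $F$ now parametrise $M^j$. At a good time $t$, the compact set $\{|F(\cdot,t)|\le\rho(t)\}\subset M$ has a connected open neighbourhood on whose closure $|F(\cdot,t)|<3$. The same neighbourhood serves at nearby times, so the set of good times is relatively open.

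Suppose that $t_*$ is the first time which is not good. The function $f:=|F|^2+(2n+1)t$ satisfies $(\pd_t-\Delta)f=1$, and $\{|F|\le\rho\}=\{f\le1\}$. If $f(q,t_*)\le1$, then there are points $q'$ arbitrarily close to $q$ such that $f(q',t)\le1$ for all $t<t_*$ near $t_*$. To see this, note that if $q$ is not a local minimum of $f(\cdot,t_*)$, we may choose $q'$ with $f(q',t_*)<1$. If it is, then $\pd_tf(q,t_*)\ge1$ and we may take $q'=q$.

Any two points of $\{f(\cdot,t_*)\le1\}$ can therefore be moved slightly so as to lie in $\{f(\cdot,t)\le1\}$ at a good time $t$ with $\sup_M|F(\cdot,t)-F(\cdot,t_*)|<1$. They are then joined by a path in $M$ on which $|F(\cdot,t)|<2$, and hence $|F(\cdot,t_*)|<3$. So $t_*$ is good, a contradiction. In particular, time zero is good.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

Suppose that $\Lambda_j:=\Lambda(t_j)\to\infty$ for some $t_j\to T$. Choose distinct $x_j,y_j\in M_{t_j}$ with $d_{t_j}(x_j,y_j)\ge\frac12\Lambda_jr_j$, where $r_j:=|x_j-y_j|$. After passing to a subsequence, $(x_j,t_j,r_j)$ defines a rescaling sequence $M^j$ with a limit $\cM$. The slice $M^j_0$ contains $0$ and a unit vector $v_j$, and
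\begin{equation}\label{eq:extremal}
d^j_0(0,v_j)\ge\tfrac12\Lambda_j,\qquad d^j_0(x,y)\le\Lambda_j|x-y|\quad\text{for all }x,y\in M^j_0.
\end{equation}

We claim that there is $R<\infty$ such that $0$ and $v_j$ are joined by a path in $M^j_0\cap B_R$ for infinitely many $j$. If $r_\infty>0$, this holds because the $M^j_0$ are connected and uniformly bounded. If $r_\infty=0$, choose $R_m\to\infty$ such that the rescalings of $\cM$ at scale $R_m$ converge to a blow-down, which is nonempty since $\Theta(0)\ge1$. If the claim were false, we could choose $j_m\to\infty$ so quickly that $R_mr_{j_m}\to0$, the rescalings of $M^{j_m}$ at scale $R_m$ converge to the same blow-down, and $0$ and $v_{j_m}$ are not joined in $M^{j_m}_0\cap B_{3R_m}$. This contradicts Lemma \ref{lem:connected}.

Now assign an open ball centred at $p$ to each $p\in\overline B_R$, as follows.
\begin{itemize}
\item[--] If $p\notin Z$, take a ball which misses $M^j_0$ for large $j$.
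\item[--] If $p$ is regular, take a ball whose intersection with $M^j_0$ has bounded $d^j_0$-diameter as $j\to\infty$.
\item[--] If $p$ is a neck point, take the ball of Lemma \ref{lem:cover}.
\item[--] List the exceptional points as $p_1,p_2,\dots$ by Lemma \ref{lem:countable}, and give $p_m$ the ball of radius $2^{-m-3}$.
\end{itemize}
The first two choices are possible by Properties \ref{props}. Pass to a finite subcover of $\overline B_R$. By \eqref{eq:extremal}, the intersections of $M^j_0$ with the exceptional balls have $d^j_0$-diameters which sum to at most $\frac14\Lambda_j$. So, for large $j$, the set $M^j_0\cap B_R$ is covered by open subsets of $M^j_0$ whose $d^j_0$-diameters sum to at most $C+\frac14\Lambda_j$, where $C$ is independent of $j$.

Since the path from $0$ to $v_j$ is connected, there is a finite chain of distinct members of this cover, each meeting the next, which leads from $0$ to $v_j$. Therefore
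\[
\tfrac12\Lambda_j\le d^j_0(0,v_j)\le C+\tfrac14\Lambda_j
\]
for infinitely many $j$. This contradicts $\Lambda_j\to\infty$.\qed

\section{The diameter and the final slice}\label{sec:final}

Let $M_T$ be the set of limits of sequences $x_i\in M_{t_i}$ with $t_i\to T$. The first assertion below recovers the diameter bounds of \cite{GH,HJ}.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, the intrinsic diameter of $M_t$ is bounded on $[0,T)$. Moreover, any $x,y\in M_T$ are joined by a path in $M_T$ of length at most $C|x-y|$.
\end{corollary}
\begin{proof}
The flow stays in a fixed ball, so \eqref{eq:main} bounds the diameter. By comparison with spheres, every point of $M_T$ lies within $\sqrt{2n(T-t)}$ of $M_t$. Choose $x_t,y_t\in M_t$ converging to $x,y$, and apply \eqref{eq:main} and the Arzel\`a--Ascoli theorem to minimising geodesics from $x_t$ to $y_t$.
\end{proof}

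\section{Failure of the estimate in higher dimensions}\label{sec:counter}

We now prove Theorem \ref{thm:counter}. Let $n\ge3$ and $k:=n-2$, and note that $n\le3k$. We write points of $\R^{n+1}$ as $(z,w)\in\R^2\times\R^{k+1}$, with polar coordinates $(r,\theta)$ for $z$.

We recall some facts about a compact smooth domain $K_0$ with strictly mean convex boundary. Its level set flow is $K_t=\{u\ge t\}$, where the \emph{arrival time} $u:K_0\to[0,\infty)$ is continuous \cite{ES}. By the avoidance principle, $u$ (extended by zero) depends continuously on $K_0$ in the uniform norm. Before the first singular time $T$ we have $\pd K_t=M_t$, and $u$ is smooth with $|Du|=1/H\ne0$ on $\{u<T\}$. At a singular point $(p,T)$, the rescaled flow
\[
\Sigma_\tau:=\frac{M_t-p}{\sqrt{T-t}},\qquad\tau:=-\log(T-t),
\]
converges locally smoothly, with multiplicity one, to a unique rotation $\cC$ of $S^m(\sqrt{2m})\times\R^{n-m}$, where $1\le m\le n$ \cite{W03,HK,CM15}. We use the following part of the $C^1$ normal form theorem of Sun--Xue.

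\begin{theorem}[{\cite[Theorem 1.3]{SX}}]\label{thm:SX}
If $\cC=\{|w|^2=2k\}$, then one of the following holds.
\begin{enumerate}[(a)]
\item There is $c>0$ such that the graph function of $\Sigma_\tau$ over $\cC$ is $O(\e^{-c\tau})$ in $C^1$ on compact sets.
\item There is a nonzero orthogonal projection $\Pi$ of $\R^2$ such that, for every $B>0$ and all large $\tau$, the part of $\Sigma_\tau$ in $B_{B\sqrt\tau}$ is a graph over $\cC$ on which
\[
|w|^2=2k\left(1+\frac{|\Pi z|^2}{2\tau}+o(1)\right)\quad\text{uniformly as }\tau\to\infty.
\]
\end{enumerate}
\end{theorem}

\subsection{A family of rings}

For $a\in[0,16]$, set
\[
h_a(s):=(1-s^2)(1+as^2),\qquad\lambda(\theta):=1+L(1-\cos\theta),
\]
and
\[
K^a_0:=\left\{|w|^2\le\varepsilon^2\lambda(\theta)^2\,h_a\!\left(\frac{r-R}{\lambda(\theta)}\right)\right\}.
\]
For $R>1+2L$, the boundary $M^a_0$ is a smooth embedded $S^1\times S^{n-1}$, which is thinnest at $\theta=0$. It is invariant under $O(k+1)$, and under reflection in the hyperplane $P=P_0\cup P_\pi$, where $P_0:=\{\theta=0\}$ and $P_\pi:=\{\theta=\pi\}$. Consider the segment
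\[
S:=\{\theta=0,\ w=0,\ |r-R|\le1\},
\]
with coordinate $s=r-R$. Let $g_a$ be the restriction to $S$ of the arrival time of $K^a_0$. We call $g_a$ \emph{quasiconcave} if its superlevel sets are intervals. This property is preserved under uniform limits.

\begin{lemma}\label{lem:rings}
We may choose $\varepsilon$ small, then $L$ large, then $R$ large, so that for all $a\in[0,16]$:
\begin{enumerate}[(i)]
\item $M^a_0$ is three-convex, and $M^0_0$ is two-convex;
\item $g_a\le1$, and $g_{16}$ is not quasiconcave;
\item $\cF_{p,\sigma}(M^a_0)<\Theta_n$ for all $p\in P_\pi$ and $0<\sigma\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $R\to\infty$, the hypersurface $M^a_0$ converges smoothly near each of its points, uniformly in $a$, to $\R\times\lambda N^a$. Here $\lambda\in[1,1+2L]$ is the local value of $\lambda(\theta)$, and $N^a\subset\R\times\R^{k+1}$ is the zero set of $G:=|w|^2-\varepsilon^2h_a(s)$. The hypersurface $N^a$ has $k$ principal curvatures equal to $2/|DG|$, and the remaining one is at least $-\varepsilon^2\max_{[-1,1]}|h_a''|/|DG|$. Also, $N^0$ is an ellipsoid. This gives (i).

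The supremum of the Gaussian integrals of $N^a$ at scales at most $(1+2L)^{-1}$ tends to $1$ as $L\to\infty$, uniformly in $a$. Since $\lambda(\pi)=1+2L$, this gives (iii).

For (ii), let $(z_0,0)\in S$ have coordinate $s_0$, and set
\[
\psi:=|w|^2-\varepsilon|z-z_0|^2+(2k-4\varepsilon)t.
\]
The trace of $D^2\psi$ on any hyperplane is at least $\pd_t\psi$, so $\max_{K^a_t}\psi$ is nonincreasing by the comparison principle. Hence
\[
(2k-4\varepsilon)g_a(s_0)\le\max_{K^a_0}\big(|w|^2-\varepsilon|z-z_0|^2\big).
\]
As $R\to\infty$, the right-hand side tends, uniformly in $a$ and $s_0$, to
\[
\max_{|s|\le1}\big(\varepsilon^2h_a(s)-\varepsilon(s-s_0)^2\big)=\varepsilon^2h_a(s_0)+O(\varepsilon^3).
\]
We may thus arrange that $g_a\le1$ and $g_{16}(0)\le\frac76\cdot\frac{\varepsilon^2}{2k}$. On the other hand, $h_{16}(\pm1/\sqrt2)=\frac92$, so $K^{16}_0$ contains the balls of radius $2\varepsilon$ about the points $s=\pm1/\sqrt2$ of $S$. Comparison with spheres gives
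\[
g_{16}(\pm1/\sqrt2)\ge\frac{4\varepsilon^2}{2n}\ge\frac43\cdot\frac{\varepsilon^2}{2k}>g_{16}(0).\qedhere
\]
\end{proof}

Fix these parameters, and let $T_a$ be the first singular time of the flow $M^a_t$ of $M^a_0$. By symmetry, the gradient of the arrival time is parallel to $S$ along $S$. Therefore
\begin{equation}\label{eq:nocrit}
g_a'\ne0\quad\text{wherever}\quad 0<g_a<T_a.
\end{equation}
In particular, $T_a\le\max g_a\le1$.

\subsection{The singularities at the first singular time}

Let $\nu$ be the outward unit normal. For any Killing field $X$, the function $J:=\langle X,\nu\rangle$ is bounded and satisfies $\pd_tJ=\Delta J+|A|^2J$. Since $2h_a-sh_a'=2+2as^4>0$, the function $\lambda^2h_a(s/\lambda)$ has positive derivative in $\lambda$. Thus, at time zero,
\begin{equation}\label{eq:signs}
\langle-\pd_\theta,\nu\rangle>0\ \text{ on }\{0<\theta<\pi\},\qquad\langle e,\nu\rangle>0\ \text{ on }\{\langle w,e\rangle>0\},
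\end{equation}
for every unit vector $e\in\R^{k+1}$. By symmetry, these functions vanish on the boundaries of the indicated regions. So \eqref{eq:signs} holds for all $t<T_a$ by the maximum principle. The second inequality implies that, for $t<T_a$,
\begin{equation}\label{eq:vertical}
(z,w)\in K^a_t\quad\Longrightarrow\quad(z,0)\in K^a_t.
\end{equation}
Let $e_1$ be the unit normal to $P$ which points into $\{0<\theta<\pi\}$, and let $e_2$ be a unit vector parallel to $S$.

\begin{lemma}\label{lem:types}
Every singular point $p$ at time $T_a$ lies on $S$, and its tangent flow $\cC$ is of one of two types:
\begin{enumerate}[(I)]
\item $\cC$ has axis $\R e_1$. In this case $g_a$ is quasiconcave, and $g_a<T_a$ on $S\setminus\{p\}$.
\item $\cC=\{|w|^2=2k\}$. In this case alternative (b) of Theorem \ref{thm:SX} holds.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with a lower bound for positive Jacobi fields, using the standard logarithmic test function argument. Write $\Sigma_\tau$ as a graph over $\cC$, and regard $J=\langle X,\nu\rangle$ as a function on $\cC$. Let $\mu$ be the Gaussian measure on $\cC$, and $\operatorname{div}_\mu$ the corresponding divergence. Then
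\[
\pd_\tau J=\operatorname{div}_\mu(Q\nabla J)+\langle b,\nabla J\rangle+cJ,
\]
where $Q$ is symmetric, and $Q\to\mathrm{id}$, $b\to0$ and $c\to|A_\cC|^2=\frac12$ locally uniformly. Let $\varphi\in C_c^\infty(\cC)$ satisfy $\int\varphi^2d\mu=1$, and suppose that $J>0$ on its support for large $\tau$. Put $\xi:=\nabla\varphi-\frac12\varphi Q^{-1}b$ and $\chi:=\varphi\nabla\log J$. Integrating by parts,
\[
\frac d{d\tau}\int\varphi^2\log J\,d\mu=\int\big(c\varphi^2+\langle Q\chi,\chi-2\xi\rangle\big)d\mu\ge\int\big(c\varphi^2-\langle Q\xi,\xi\rangle\big)d\mu.
\]
Therefore
\begin{equation}\label{eq:growth}
\liminf_{\tau\to\infty}\frac1\tau\int\varphi^2\log J\,d\mu\ge\frac12-\int|\nabla\varphi|^2d\mu.
\end{equation}

If $p\notin P$, or if $p$ has nonzero $w$-component, then \eqref{eq:signs} and the symmetry provide a bounded $J$ which is positive near $p$. We may then take $\varphi$ to approximate a constant, so that the right-hand side of \eqref{eq:growth} is positive. This is impossible for bounded $J$. Also $p\notin P_\pi$, since the density there is less than $\Theta_n$ by Lemma \ref{lem:rings}(iii) and $T_a\le1$. Hence $p\in S$.

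Passing to the limit in \eqref{eq:signs}, the outward normal of $\cC$ satisfies $\langle\nu,e_1\rangle\le0$ wherever $\langle x,e_1\rangle>0$. Let $E$ be the orthogonal complement of the axis of $\cC$. If $e_1$ had nonzero projection to $E$, the point of $\cC$ in the direction of this projection would violate the inequality. So $E\subset\R e_2\oplus\R^{k+1}$. Now $\dim E\ge2$, and $E$ is $O(k+1)$-invariant by the uniqueness of $\cC$. So $E$ is $\R e_2\oplus\R^{k+1}$ or $\R^{k+1}$. These are the two types.

In type (I), for $t$ near $T_a$ the hypersurface $M^a_t$ crosses $S$ transversally at two points, one on each side of $p$, which move continuously and converge to $p$. So $g_a<T_a=g_a(p)$ on a punctured neighbourhood of $p$. By \eqref{eq:nocrit}, $g_a$ then decreases strictly from $p$ to each end of $S$.

In type (II), take $X=-\pd_\theta$, and take $\varphi$ supported in $\cC\cap\{\langle x,e_1\rangle>0\}$. The first Dirichlet eigenvalue of $-\operatorname{div}_\mu\nabla$ on this region is $\frac12$, with eigenfunction $\langle x,e_1\rangle$. So the right-hand side of \eqref{eq:growth} can be made arbitrarily close to zero. But $X$ is everywhere parallel to the axis of $\cC$, so $|J|$ is bounded by a multiple of the gradient of the graph function. Alternative (a) of Theorem \ref{thm:SX} would therefore bound the left-hand side of \eqref{eq:growth} by a negative constant independent of $\varphi$. Hence (b) holds.
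\end{proof}

\subsection{The critical parameter}

\begin{lemma}\label{lem:critical}
There is $a\in(0,16]$ such that $\{g_a\ge T_a\}$ is a (possibly degenerate) interval, one of whose endpoints is a singular point of type (II) at time $T_a$.
\end{lemma}
\begin{proof}
Let $\cN$ be the set of $a$ for which some singular point at time $T_a$ has type (I). Uniform two-convexity is preserved by the flow \cite{HS} and excludes type (II), so $0\in\cN$. By Lemmas \ref{lem:rings}(ii) and \ref{lem:types}, $16\notin\cN$.

We claim that $\cN$ is relatively open. Suppose that $a\in\cN$, with singular point $p$ of type (I), and that $a_i\to a$ with $a_i\notin\cN$. Choose singular points $p_i\in S$ of $M^{a_i}$ at the times $T_{a_i}=g_{a_i}(p_i)$. They have density $\Theta_k$. Along a subsequence, $p_i\to p'\in S$ and $T_{a_i}\to T':=g_a(p')$. Here $T'\le T_a$ by Lemma \ref{lem:types}, and $T'>0$ by short-time existence. The flows converge smoothly on compact subsets of $[0,T')$, so by monotonicity the density of $M^a$ at $(p',T')$ is at least $\Theta_k$. But this density is $\Theta_{k+1}$ if $p'=p$, and is $1$ otherwise, since then $T'<T_a$. This contradicts \eqref{eq:stone}.

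Let $a:=\min([0,16]\setminus\cN)>0$. Then $g_a$ is a uniform limit of quasiconcave functions, so it is quasiconcave, and $I:=\{g_a\ge T_a\}$ is an interval. All singular points at time $T_a$ have type (II) and lie in $I$. Let $p$ be one of them, and suppose that it is not an endpoint. Since $g_a(p)=T_a$, quasiconcavity forces $g_a\equiv T_a$ between $p$ and one endpoint $q$ of $I$. If $(q,T_a)$ were a regular point, then $K^a_{T_a}$ would be a smooth domain near $q$, with boundary orthogonal to $S$ by symmetry. The points of $I\setminus\{q\}$ near $q$ would lie in its interior, and would thus have $g_a>T_a$. So $q$ is singular.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:counter}}

Fix $a$ and the singular endpoint $p$ given by Lemma \ref{lem:critical}, and drop $a$ from the notation. Orient $e_2$ so that
\begin{equation}\label{eq:slit}
u(p+se_2)<T\quad\text{whenever }s>0\text{ and }p+se_2\in S.
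\end{equation}
These points form the slit. We show that it is much narrower than it is long.

Let $\Pi\ne0$ be the projection in Theorem \ref{thm:SX}(b), and set $D(t):=\sqrt{\tau(T-t)}$, which tends to zero as $t\to T$. We claim that, for each fixed $\zeta\in\R^2$,
\begin{equation}\label{eq:survive}
|\Pi\zeta|\ge3\quad\Longrightarrow\quad u\big(p+D(t)\zeta\big)>T\ \text{ for all $t$ near $T$}.
\end{equation}
Indeed, within distance $o(D(t))$ of this point, the tube $M_t$ has squared radius at least $2k(T-t)(\frac{11}2+o(1))$. So $K_t$ contains the ball about the point with squared radius $8k(T-t)$. This ball survives for a time $\frac{4k}n(T-t)>T-t$, which proves \eqref{eq:survive}.

If $\Pi e_2\ne0$, then \eqref{eq:survive}, applied to a large multiple of $e_2$, contradicts \eqref{eq:slit}. So $\Pi$ is the projection onto $\R e_1$.

Now let $N>1$ be arbitrary. By \eqref{eq:survive}, there is an arbitrarily small $D>0$ such that the two points
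\[
q_\pm:=p+NDe_2\pm3De_1
\]
satisfy $u(q_\pm)>T$. We take $D$ so small that their midpoint lies on $S$ and $ND<\operatorname{dist}(S,P_\pi)$. By \eqref{eq:slit}, for all $t$ sufficiently close to $T$, the set $K_t$ contains no point $p+se_2\in S$ with $s\ge D$. By \eqref{eq:vertical}, it follows that
\begin{equation}\label{eq:wall}
\langle x-p,e_2\rangle<D\quad\text{for all }x\in K_t\cap P_0.
\end{equation}

For such $t$, the points $q_\pm$ lie in $K_t$ and their midpoint does not. The segment between them therefore contains points $x_\pm\in M_t$ on opposite sides of $P$, with
\[
|x_+-x_-|\le6D\quad\text{and}\quad\langle x_\pm-p,e_2\rangle=ND.
\]
Any path in $M_t$ from $x_+$ to $x_-$ meets $P_0$ or $P_\pi$. By \eqref{eq:wall} and the choice of $D$, its length is at least $(N-1)D$ in either case. Hence
\[
\liminf_{t\to T}\Lambda(t)\ge\frac{N-1}6.
\]
Since $N$ was arbitrary, $\Lambda(t)\to\infty$.\qed

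\end{document}
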